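\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\row}{\mathrm{row}}
\newcommand{\sg}{\mathsf s}
\newcommand{\Gr}{\mathsf G}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\title[A Sharp Threshold]{Finite Free Entropy and a Sharp Threshold for Free Group Factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct two variables with finite free entropy which generate a strongly solid factor having the Haagerup property and the complete metric approximation property, but no embedding into a free group factor. This answers a question left open by N.~Brown. The variables have the form $Y+S$, where $S$ is semicircular and $Y$ is free from $S$, of row norm at most $1$ and of arbitrarily small $2$-norm. Under the same constraints $W^*(Y+S)$ can contain any prescribed separable tracial von Neumann algebra. The constant $1$ is optimal: for $r<1$, every perturbation of row norm at most $r$ and sufficiently small $2$-norm generates a free group factor.
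\end{abstract}

\maketitle

\section{Introduction}

Many structural results about free group factors use only that they have generators of finite free entropy $\chi$ (see \cite{voi:survey}). Answering a question of Shlyakhtenko, Brown \cite{brown} showed that an algebra with such generators need not embed into a free group factor. After rescaling, his examples are
$$W^*(Y+S)=W^*(Y_1+S_1,\dots,Y_n+S_n),$$
where $S$ is a standard semicircular system free from $Y$, and $Y$ is a very large multiple of a generating tuple of a factor with property T or with Haagerup invariant $\Lambda>1$. The obstruction is the failure of an approximation property, and the following question was left open in \cite{brown}.

\begin{center}
{\em Must a factor with the Haagerup property and with generators of finite free entropy be a free group factor?}
\end{center}

Later work showed that the algebras $W^*(Y+S)$ resemble free group factors closely. They are full, prime and without Cartan subalgebras \cite{dab,di}, and Brown's examples are not strongly $1$-bounded \cite{jung}. Houdayer and Shlyakhtenko \cite{hs} found strongly solid factors with the Haagerup property and $\Lambda=1$ which are not free group factors, but those factors have no generators of finite free entropy. In the opposite direction, free transport \cite{gs} shows that small analytic perturbations of the semicircular law generate $L(\F_n)$. This suggests a second question.

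\begin{center}
{\em How large must $Y$ be if $W^*(Y+S)$ is not a free group factor?}
\end{center}

We answer the first question, and we answer the second for perturbations of small $2$-norm. Put $\|Y\|_{\row}=\|\sum Y_i^2\|^{1/2}$ and $\|Y\|_2=\tau(\sum Y_i^2)^{1/2}$. Our main result, Theorem \ref{thm:main}, holds for every $n\ge2$. It gives tuples with $\|Y\|_{\row}\le1$ and $\|Y\|_2$ arbitrarily small such that $\chi(Y+S)>-\infty$ and $W^*(Y+S)$ is strongly solid, has the Haagerup property and $\Lambda=1$, and does not embed into a free group factor. With the same bounds on $Y$, one can instead make $W^*(Y+S)$ contain any given separable tracial algebra, the entropy being finite if that algebra embeds into $R^\omega$. On the other hand, if $r<1$, $\|Y\|_{\row}\le r$ and $\|Y\|_2\le\delta(n,r)$, then $W^*(Y+S)\cong L(\F_n)$. (The free group factors have recently been shown to be mutually isomorphic \cite{openai}. We do not use this.)

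The number $1$ is also the threshold at which a finite rank perturbation of a Gaussian matrix produces an outlying eigenvalue \cite{bbp,peche}. Just above it we create infinitely many outlying spectral bands, and from these we rebuild an exact copy of a prescribed factor, where \cite{brown} needed only approximate containment. Below it we show that the conditional expectation of $Y$ onto $W^*(Y+S)$ is an analytic function of $Y+S$.

Section 2 collects the background. The reconstruction is carried out in Section 3 and the isomorphism theorem is proved in Section 4. Section 5 combines them. In the last section we show that many free products $P*L(\F_m)$ themselves have generators of finite free entropy, and we state the part of this problem that we could not settle.

\section{Notation and Background}

Tracial von Neumann algebras have separable predual, and inclusions are unital and trace preserving unless we say otherwise. We write $R$ for the hyperfinite II$_1$-factor and call an algebra \emph{embeddable} if it embeds into $R^\omega$. Embeddability is preserved by tensor products, free products and crossed products by amenable groups (see \cite{ozawa,voi:asy}). An algebra is \emph{strongly solid} if the normalizer of each diffuse amenable subalgebra generates an amenable algebra. For the Haagerup property and the invariant $\Lambda$ see \cite[Section 2]{brown}. Strong solidity, the Haagerup property and the condition $\Lambda=1$ all pass to subalgebras.

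\subsection{Semicircular Perturbations}

Given $(P,\tau)$, let $M=P*L(\F_n)$, where $L(\F_n)=W^*(S_1,\dots,S_n)$ and the $S_i$ are free semicircular elements of variance one. Let $\Omega\in L^2(M)$ be the trace vector. In the Fock space model \cite{shl} we have $S_i=\ell_i+\ell_i^*$, with operators $\ell_i$ on $L^2(M)$ satisfying
\begin{equation}\label{eq:fock}
\ell_i^*x\ell_j=\delta_{ij}\tau(x)1,\qquad \ell_i^*x\Omega=0\qquad(x\in P).
\end{equation}
In particular $\|x\ell_i\|=\|\ell_i^*x\|=\|x\|_2$. The letter $Y$ always denotes a self-adjoint tuple in $P$.

\begin{thm}[\cite{voi:survey,dab}]\label{thm:factor}
The free Fisher information satisfies $\Phi^*(Y+S)\le n$. If $n\ge2$, then $W^*(Y+S)$ is a II$_1$-factor.
\end{thm}

Put $\chi_n=\chi(S)=\frac n2\log(2\pi e)$. Voiculescu's variance bound \cite{voi:survey} gives $\chi(X)\le\chi_n+\frac12\|Y\|_2^2$ for every $n$-tuple $X$ with $\|X\|_2=\|Y+S\|_2$. The following lower bound is a standard consequence of asymptotic freeness \cite{voi:asy}.

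\begin{lem}\label{lem:entropy}
If $P$ is embeddable, then $\chi(Y+S)\ge\chi_n$. If in addition $a\in P$ is a standard semicircular element, then $\chi(a,Y+S)\ge\chi_{n+1}$.
\end{lem}

\begin{proof}
Take norm bounded $k\times k$ matrices $(A_k,B_k)$ converging in law to $(a,Y)$, and independent GUE matrices $G_k^0$ and $G_k=(G^1_k,\dots,G_k^n)$. Matching eigenvalues gives unitaries $U_k$, depending measurably on $G_k^0$, with $\|U_kA_kU_k^*-G_k^0\|_2\to0$ in probability. By asymptotic freeness, $(G_k^0,U_kB_kU_k^*+G_k)$ lies in any given microstate space of $(a,Y+S)$, with a large norm cutoff, with probability tending to one. This tuple is the image of $(G_k^0,G_k)$ under a bijection preserving Lebesgue measure. So the microstate space has the same volume as a set of GUE probability tending to one, which gives the lower bound $\chi_{n+1}$. For the first assertion omit $A_k$, $G_k^0$ and $U_k$.
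\end{proof}

\subsection{Singular Bimodules}

A $B$-$B$ bimodule is \emph{coarse} if it is contained in a multiple of $L^2(B)\otimes L^2(B)$, and \emph{singular} if it has no nonzero coarse sub-bimodule. The role of this notion in free entropy theory was found by Voiculescu \cite{voi:III} and developed by Hayes \cite{hayes}.

For $B\subset M$, the space $L^2(M)$ is uniquely the direct sum of a singular and a coarse $B$-$B$ bimodule. The projection $\sg_B$ onto the singular summand is central in the von Neumann algebra generated by the left and right actions of $B$. Hence it preserves every closed sub-bimodule. We call vectors in its range \emph{singular over $B$}. If $C\subset B$, then coarse $B$-$B$ bimodules are coarse over $C$, so
\begin{equation}\label{eq:mono}
\sg_C\le\sg_B.
\end{equation}
If $A=L^\infty(\nu)$ is diffuse abelian, a vector is singular over $A$ exactly when its spectral measure for the two actions is singular with respect to $\nu\times\nu$. Elements commuting with $A$ and partial isometries normalizing $A$ are examples.

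In $M=P*L(\F_n)$ the $P$-$P$ bimodule $L^2(M)\ominus L^2(P)$ is coarse. Therefore, if $Q\subset M$ is a von Neumann subalgebra and $B\subset P\cap Q$, then
\begin{equation}\label{eq:filter}
\sg_BE_P(x)=\sg_Bx\in L^2(P)\cap L^2(Q)=L^2(P\cap Q)\qquad(x\in Q).
\end{equation}

Our obstruction to embedding is the following theorem of Hayes, Jekel and Kunnawalkam Elayavalli. It rests on the solution of the Peterson--Thom conjecture \cite{hayes:pt,bc,boco}.

\begin{thm}[{\cite[Theorem 1.3]{hjk}}]\label{thm:pt}
If $t>1$ and $B\subset L(\F_t)$ is diffuse and amenable, then the vectors singular over $B$ generate an amenable von Neumann algebra.
\end{thm}

\subsection{Free Bogoljubov Crossed Products}

For a separable real Hilbert space $H$, let $\Gamma(H)''\cong L(\F_{\dim H})$ be generated by the semicircular field $s(\xi)$, $\xi\in H$. An orthogonal representation of a countable group $G$ on $H$ induces an action on $\Gamma(H)''$. Direct sums of representations give free products amalgamated over $L(G)$, and the regular representation gives $L(G)*L(\Z)$. Thus
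\begin{equation}\label{eq:bog}
(\Gamma(H)''\rtimes G)*L(\F_n)\cong\Gamma(H\oplus\ell^2_{\mathbb R}(G)^n)''\rtimes G.
\end{equation}

\begin{thm}[\cite{hs,ht}]\label{thm:hs}
If $G$ is an infinite amenable group and the representation is faithful and mixing, then $\Gamma(H)''\rtimes G$ is strongly solid, has the Haagerup property, and has $\Lambda=1$.
\end{thm}

\section{Recovering a Factor from a Perturbation}

The following is a variant of Hayes' spectral regularity \cite{hayes}.

\begin{defn}
A II$_1$-factor $P$ is \emph{singularly generated} if it contains a copy of $R$ with $R'\cap P=\mathbb C$ such that the only von Neumann algebra $R\subset B\subset P$ with $\sg_BL^2(P)\subset L^2(B)$ is $P$.
\end{defn}

By \eqref{eq:mono}, it suffices that $P$ be generated by an irreducible $R$ and by elements which are singular over subalgebras of $R$. Every II$_1$-factor contains an irreducible $R$, which can be chosen to contain a given Cartan subalgebra \cite{popa81,popa85}. So factors with a Cartan subalgebra are singularly generated. So are tensor products $N_1\bar\otimes N_2$ of II$_1$-factors, using $R_1\bar\otimes R_2$ with $R_i\subset N_i$ irreducible.

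\begin{lem}\label{lem:force}
Let $R\subset P$ be as in the definition and let $p\in R$ be a nonzero projection. There is a self-adjoint $y\in pPp$ such that the only von Neumann algebra $R\subset B\subset P$ with $\sg_By\in L^2(B)$ is $P$.
\end{lem}

\begin{proof}
All algebras $B,C$ below lie between $R$ and $P$, so they are factors. Say that $B$ \emph{absorbs} $y$ if $\sg_By\in L^2(B)$, and that $y$ \emph{forces} $C$ if every $B$ absorbing $y$ contains $C$. Let $\mathcal C$ be the set of those $C$ which, for every nonzero projection $p\in R$, are forced by a self-adjoint element of $pPp$. Then $R\in\mathcal C$, and we must show that $P\in\mathcal C$.

Given $p$, choose nonzero partial isometries $v_j\in pRp$, $j\ge0$, such that all the projections $p_j=v_j^*v_j$ and $v_jv_j^*$ are mutually orthogonal. For any $z_j\in p_jPp_j$ and sufficiently small $\lambda_j>0$, the element
\begin{equation}\label{eq:pack}
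y=\sum_j\lambda_j(v_jz_j+z_j^*v_j^*)\in pPp
\end{equation}
is self-adjoint and $z_j=\lambda_j^{-1}v_j^*yp_j$. An algebra absorbing $y$ therefore absorbs every $z_j$. It follows that $\mathcal C$ is closed under countable joins. By separability it has a largest element $C$.

Let $\mathcal K=\sg_CL^2(P)$ and let $\mathcal N\subset B(\mathcal K)$ be the von Neumann algebra generated by the two actions of $C$. Since $C$ is a factor, a normal tracial state on $\mathcal N$ would restrict to $\tau\otimes\tau$ on $C\odot C^{op}$. Its GNS representation would be a coarse bimodule contained in a multiple of $\mathcal K$, which is impossible. So $\mathcal N$ is properly infinite. If $q\in R$ is a projection of trace $1/d$, then $1\in\mathcal N$ is a sum of $d^2$ projections equivalent to $\zeta\mapsto q\zeta q$. The latter projection is thus properly infinite and equivalent to $1$. Consequently there are isometries $V_j\in\mathcal N$ with $V_j\mathcal K\subset p_j\mathcal Kp_j$.

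Fix $\zeta\in\mathcal K$. Let $z_0\in p_0Pp_0$ force $C$, choose $z_j\in p_jPp_j$ with $\|z_j-V_j\zeta\|_2<1/j$ for $j\ge1$, and define $y$ by \eqref{eq:pack}. If $B$ absorbs $y$, then $B\supset C$, and $\sg_Cz_j=\sg_C\sg_Bz_j\in L^2(B)$ by \eqref{eq:mono}. Hence
$$\zeta=\lim_jV_j^*\sg_Cz_j\in L^2(B).$$
Since $p$ was arbitrary, the algebra generated by $C$ and the affiliated operator $\zeta$ belongs to $\mathcal C$. By maximality $\zeta\in L^2(C)$. Thus $\mathcal K\subset L^2(C)$, and $C=P$.
\end{proof}

Next we describe the outlying spectral bands of a single variable. The function $H$ in the proof is the inverse of Biane's subordination function \cite{biane}. Put $\epsilon_j=2^{-j/10}$. In the next two proofs, implied constants depend only on $\eta$.

\begin{lem}\label{lem:bands}
Let $0<\eta<1$ and let $J$ be sufficiently large, depending on $\eta$. Let $p_j\in P$, $j\ge J$, be nonzero mutually orthogonal projections with $\tau(p_j)\le2^{-j/2}$, and put
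$$h=\sum_{j\ge J}h_jp_j,\qquad h_j=1+\eta+1/j.$$
There are partial isometries $v_j\in M$ with $v_j^*v_j=p_j$ and $v_jv_j^*\in W^*(h+S_1)$, elements $g_j\in(1-p_j)W^*(h)$, and numbers $0<\kappa_j\le1$ with $\kappa_j^{-1}=O(1)$, such that for $|i-j|\le2$ and $x\in P$ we have, in operator norm,
\begin{align}
v_i^*xv_j&=\sqrt{\kappa_i\kappa_j}\,p_ixp_j+\delta_{ij}\tau(g_jxg_j)p_j+O(\epsilon_j\|x\|),\label{eq:band1}\\
v_i^*S_2v_j&=O(\epsilon_j).\label{eq:band2}
\end{align}
\end{lem}

\begin{proof}
Write $\ell=\ell_1$ and $X=h+S_1$. Let $g_j$ be the inverse of $h_j-h$ on $1-p_j$ and zero on $p_j$. For $i\ne j$ we have $|h_i-h_j|^{-1}\le\min(i(i+1),j(j+1))$. Hence $\|g_j\|\le j(j+1)$ and, for large $J$,
$$\|g_j\|_2^2\le(1+\eta)^{-2}+\sum_{i\ge J}i^2(i+1)^22^{-i/2}\le(1+\eta)^{-1}.$$
Define
$$T_j=(1-g_j\ell)^{-1},\qquad\kappa_j=1-\tau(g_j^2),\qquad a_j=\sqrt{\kappa_j}\,T_jp_j.$$
The $T_j$ are uniformly bounded. From $T_j=1+g_j\ell T_j$ and \eqref{eq:fock} we obtain
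$$T_i^*xT_j=x+xg_j\ell T_j+T_i^*\ell^*g_ix+\tau(g_ixg_j)T_i^*T_j.$$
Multiply by $p_i$ on the left and $p_j$ on the right. The two middle terms become $O(\epsilon_j\|x\|)$, because $\|p_ixg_j\ell\|\le2^{-i/4}\|x\|\|g_j\|$ and similarly for the other one. Taking $x=1$ gives $a_i^*a_j=\delta_{ij}p_j+O(\epsilon_j)$. Substituting this back gives \eqref{eq:band1} with $a_i,a_j$ in place of $v_i,v_j$. Since $\ell_2^*T_jp_j=\ell_2^*p_j$ has norm at most $2^{-j/4}$, the same is true of \eqref{eq:band2}. It remains to find $v_j\in M$ with the required supports and $v_j=a_j+O(\epsilon_j)$.

On the circle $|\zeta-h_j|=2^{-j/8}$ put $g=g(\zeta)=(\zeta-h)^{-1}$ and $H(\zeta)=\zeta+\tau(g)$. The resolvent identity gives
$$\|g-(\zeta-h_j)^{-1}p_j-g_j\|=O(j^42^{-j/8}).$$
Therefore
$$\|g-g_j\|_2=O(\epsilon_j),\qquad(\zeta-h_j)g=p_j+O(\epsilon_j),\qquad H'(\zeta)=\kappa_j+O(\epsilon_j).$$
In particular $(1-g\ell)^{-1}=T_j+O(\epsilon_j)$ and $(1-\ell^*g)^{-1}=T_j^*+O(\epsilon_j)$. By \eqref{eq:fock},
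$$H(\zeta)-X=(1-\ell^*g)\,g^{-1}(1-g\ell).$$
So $H(\zeta)-X$ is invertible, and integration around the circle gives
$$q_j:=\frac1{2\pi i}\oint(H(\zeta)-X)^{-1}H'(\zeta)\,d\zeta=a_ja_j^*+O(\epsilon_j).$$
The operator $q_j$ is an integer valued continuous function of $X$, namely a winding number. Also $q_j^2-q_j=O(\epsilon_j)$. Hence $q_j$ is a projection when $J$ is large.

Finally $p_jT_j=p_j$, so $z_j=\kappa_j^{-1/2}q_jp_j\in q_jMp_j$ equals $a_j+O(\epsilon_j)$. Thus $z_j^*z_j=p_j+O(\epsilon_j)$ and $z_jz_j^*=q_j+O(\epsilon_j)$. Let $v_j$ be the polar part of $z_j$.
\end{proof}

\begin{thm}\label{thm:recover}
Let $P$ be singularly generated, $n\ge2$ and $\delta>0$. There are a self-adjoint $n$-tuple $Y$ in $P$ with $\|Y\|_{\row}\le1$ and $\|Y\|_2\le\delta$, and a unitary $u\in P*L(\F_n)$, such that
$$uPu^*\subset W^*(Y+S)\subset P*L(\F_n).$$
\end{thm}

\begin{proof}
Fix $0<\eta\le\min(1/4,\delta/5)$, put $\beta=\eta/7$, and let $J=2K$ be large.

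\emph{Step 1: the tuple.} Choose mutually orthogonal projections $p_j\in R$, $j\ge J$, with $\tau(p_j)=2^{-\lceil j/2\rceil}$, and apply Lemma \ref{lem:bands}. For $k\ge K$ choose $s_{k,0},s_{k,1}\in R$ with
$$s_{k,\alpha}^*s_{k,\alpha'}=\delta_{\alpha\alpha'}p_{2k+2},\qquad s_{k,0}s_{k,0}^*+s_{k,1}s_{k,1}^*=p_{2k},$$
in such a way that the matrix units
\begin{equation}\label{eq:units}
(s_{K,\alpha_K}\cdots s_{m,\alpha_m})(s_{K,\alpha'_K}\cdots s_{m,\alpha'_m})^*
\end{equation}
generate $p_JRp_J$. To do this, write $p_JRp_J=\bar\bigotimes M_2$, take partial isometries $r_k\in R$ from $e_{00}^{\otimes(k-K)}$ onto $p_{2k}$ with $r_K=p_J$, and set $s_{k,\alpha}=r_k(e_{00}^{\otimes(k-K)}\otimes e_{\alpha0})r_{k+1}^*$.

Let $d_k\in R$ be a partial isometry from $p_{2k+2}$ onto $p_{2k+1}$. Put
$$b=b_0+b_0^*,\qquad b_0=\sum_{k\ge K}(s_{k,0}+s_{k,1}d_k^*+d_k).$$
As $b_0$ is a sum of three partial isometries, $\|b\|\le6$. Let $\mathcal Y$ be the self-adjoint part of the closed unit ball of $p_JPp_J$. For $y\in\mathcal Y$, to be chosen in Step 3, let
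$$Y=(h-3\eta,\ \beta(b+y),\ 0,\dots,0),\qquad Q=W^*(Y+S).$$
For large $J$ we have $\|Y_1\|\le1-\eta$, $\|Y_1\|_2\le4\eta$ and $\|Y_2\|\le\eta$. So $\|Y\|_{\row}\le1$ and $\|Y\|_2\le\delta$.

\emph{Step 2: recovering a corner of $R$.} Write $O_L(\epsilon)$ for a function of $y\in\mathcal Y$ whose supremum and Lipschitz constant, both for the operator norm, are $O(\epsilon)$. Set
$$x_{ij}=\beta^{-1}(\kappa_i\kappa_j)^{-1/2}\,v_i^*(Y_2+S_2)v_j.$$
Then $v_ix_{ij}v_j^*\in Q$. We have $\tau(g_Jbg_J)=0$, since $b$ is off-diagonal with respect to the $p_j$, and we have $g_Jy=0$. Thus \eqref{eq:band1} and \eqref{eq:band2} give
$$x_{JJ}=y+O_L(\epsilon_J),\qquad x_{ij}=p_ibp_j+O_L(\epsilon_j)\quad(0<|i-j|\le2).$$

The row $U_k=(s_{k,0},s_{k,1})$ is a unitary from $p_{2k+2}\oplus p_{2k+2}$ onto $p_{2k}$, and
$$\Sigma_k:=(x_{2k,2k+2},\ x_{2k,2k+1}x_{2k+1,2k+2})=U_k+O_L(\epsilon_{2k}).$$
So $U_k'=(s'_{k,0},s'_{k,1}):=(\Sigma_k\Sigma_k^*)^{-1/2}\Sigma_k$ is a unitary between the same projections, and the binomial series gives $U_k'=U_k+O_L(\epsilon_{2k})$. Moreover
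\begin{equation}\label{eq:inQ}
v_{2k}s'_{k,\alpha}v_{2k+2}^*\in Q.
\end{equation}

For $m\ge k\ge K$ define unitaries $w_k^m\in p_{2k}Mp_{2k}$ by
$$w_m^m=p_{2m},\qquad w_k^m=U_k'(w_{k+1}^m\oplus w_{k+1}^m)U_k^*.$$
Then $\|w_k^{m+1}-w_k^m\|=\|U_m'-U_m\|$, and the Lipschitz constant of $w_k^m$ is at most the sum of those of $U_k',\dots,U'_{m-1}$. Hence the norm limits $w_k=\lim_mw_k^m$ exist, and
$$w:=w_K=p_J+O_L(\epsilon_J),\qquad w_ks_{k,\alpha}=s'_{k,\alpha}w_{k+1}.$$
It follows that $w$ conjugates \eqref{eq:units} to the same expression in the $s'_{k,\alpha}$. By \eqref{eq:inQ}, the partial isometry $V=v_Jw$ satisfies $V(p_JRp_J)V^*\subset Q$. This holds for every $y\in\mathcal Y$.

\emph{Step 3: recovering $P$.} Let $y_*\in p_JPp_J$ be given by Lemma \ref{lem:force}, scaled so that $\|y_*\|\le1/2$. The map $\Psi(y)=E_P(w^*x_{JJ}w)$ takes self-adjoint values in $p_JPp_J$, and $\Psi(y)=y+O_L(\epsilon_J)$. For large $J$ the map $y\mapsto y_*+y-\Psi(y)$ is therefore a strict contraction of $\mathcal Y$. Let $y$ be its fixed point, so that
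$$E_P(V^*(Y_2+S_2)V)=\beta\kappa_Jy_*.$$

By Theorem \ref{thm:factor}, $Q$ is a II$_1$-factor. Choose partial isometries $f_i\in R$ and $f_i'\in Q$, $1\le i\le2^K$, with initial projections $f_1=p_J$ and $f_1'=VV^*$ respectively, such that $\sum f_if_i^*=\sum f_i'f_i'^*=1$. Then $u=\sum f_i'Vf_i^*$ is a unitary with $up_J=V$ and $uRu^*\subset Q$. The algebra $u^*Qu$ contains $R$ and $V^*(Y_2+S_2)V$. By \eqref{eq:filter}, the algebra $B=P\cap u^*Qu$ satisfies $\sg_By_*\in L^2(B)$. Hence $B=P$.
\end{proof}

\section{Perturbations of Norm Less Than One}

In this section $P$ is arbitrary. We fix $1/2\le r<\theta<1$ and assume that $\|Y\|_{\row}\le r$ and $\|Y\|_2\le\delta$. Every smallness condition on $\delta$ will depend only on $n$, $r$ and $\theta$. For $0\le s\le1$ put $X_s=sY+S$. For a word $v=v_1\cdots v_l$ in the letters $1,\dots,n$ and a tuple $x$ we write $x_v=x_{v_1}\cdots x_{v_l}$.

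The first lemma is a form of Moser's flow argument, which was applied to free transport in \cite{dgs,jls}. Polynomials are noncommutative and have scalar coefficients.

\begin{lem}\label{lem:flow}
Suppose that for each $s_0\in[0,1]$ there are an open norm ball $\mathcal U\subset M^n$ centered at $X_{s_0}$ and maps $F_s:\mathcal U\to M^n$, for $s$ near $s_0$, with the following properties. Each $F_s$ is a uniform limit of polynomial maps, $s\mapsto F_s$ is continuous for the uniform norm, and $F_s(X_s)=E_{W^*(X_s)}(Y)$. Then there is a trace preserving isomorphism $C^*(1,X_1)\cong C^*(1,X_0)$.
\end{lem}

\begin{proof}
Replacing $F_s(Z)$ by $\frac12(F_s(Z)+F_s(Z^*)^*)$, we may assume that $F_s$ preserves self-adjointness. The $F_s$ are bounded and holomorphic, hence uniformly Lipschitz on smaller balls. For $s,t$ near $s_0$, the flow $\varphi_{t,s}$ of $\dot Z=F_t(Z)$ from time $s$ to time $t$ is thus defined on the concentric ball of half the radius. It preserves self-adjointness, and by Picard iteration it is a uniform limit of polynomial maps on that ball. For $s$ near $s_0$ put $Z_s=\varphi_{s_0,s}(X_s)$. Then $X_s=\varphi_{s,s_0}(Z_s)$, so $C^*(1,Z_s)=C^*(1,X_s)$.

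Put $W=Y-F_s(X_s)$. The entries of $W$ are orthogonal to $W^*(X_s)$. By traciality, the derivative of $\tau\circ p$ at $X_s$ in the direction $W$ vanishes for every polynomial $p$. By Cauchy's estimate this remains true for uniform limits of polynomials, such as $p\circ\varphi_{s_0,s}$. Since
$$Z_{s+t}=\varphi_{s_0,s}(\varphi_{s,s+t}(X_{s+t}))=\varphi_{s_0,s}(X_s+tW+o(t)),$$
we get $\frac d{ds}\tau(p(Z_s))=0$. So $Z_s$ has the law of $X_{s_0}$. As $\tau$ is faithful, the isomorphism class of $(C^*(1,X_s),\tau)$ is locally constant in $s$.
\end{proof}

To construct $F_s$ for every $r<1$ we use norms adapted to $Y$. Let $\rho_j$ be right multiplication by $Y_j$ on $L^2(P)$. Call an $n$-tuple $x$ of Hilbert space operators \emph{admissible} if
$$\max_j\|x_j\|\le2,\qquad\Big\|\sum_jx_j\otimes\rho_j\Big\|\le\theta.$$
Admissibility is preserved by ampliation and by multiplying the tuple on either side by a contraction. By the Cauchy--Schwarz inequality and $\|\sum\rho_j^2\|\le r^2$, the tuples
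\begin{equation}\label{eq:adm}
(\theta/r)(\ell_j)_j,\qquad(\theta/r)(\ell_j^*)_j,\qquad Y/\theta,\qquad(0,\dots,0,1,0,\dots,0)
\end{equation}
are admissible. Let $\mathcal F_l$ be the vector space with basis $\{e_v:|v|=l\}$, normed by
$$\Big\|\sum_vc_ve_v\Big\|=\sup\Big\|\sum_vc_v\,x^1_{v_1}\cdots x^l_{v_l}\Big\|,$$
where $x^1,\dots,x^l$ run over admissible tuples on a common Hilbert space. Let $\mathcal F$ be the $\ell^1$-sum of the $\mathcal F_l$, $l\ge0$.

\begin{lem}\label{lem:series}
If $\delta$ is small, there are constants $C,\eta>0$ and polynomials $B_v^s(Z)=Z_v+(\text{lower degree terms})$ such that
$$B_v^s(X_s)\Omega=\omega_v\Omega,\qquad\text{where }\omega_j=sY_j+\ell_j,$$
and the following holds. For $c\in\mathcal F_l$ and $Z\in M^n$ within $\eta$ of both $X_s$ and $X_t$,
$$\Big\|\sum_vc_vB_v^s(Z)\Big\|\le C\|c\|,\qquad\Big\|\sum_vc_v(B_v^s(Z)-B_v^t(Z))\Big\|\le C|s-t|\,\|c\|.$$
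\end{lem}

\begin{proof}
Consider formal series $T=\sum T_vz_v$ in noncommuting indeterminates $z_j$, with coefficients in $B(L^2(M))$ commuting with the $z_j$. Write $x\cdot z=\sum x_jz_j$. Call a series \emph{elementary} if it is a constant of norm at most one or a product $(x^1\cdot z)\cdots(x^l\cdot z)$ with each $x^k$ admissible. Elementary series form a semigroup. Their absolutely convergent linear combinations, with the quotient $\ell^1$-norm, form a Banach algebra $\mathcal E$. By construction,
\begin{equation}\label{eq:pair}
\Big\|\sum_{|v|=l}c_vT_v\Big\|\le\|c\|\,\|T\|_{\mathcal E}\qquad(c\in\mathcal F_l).
\end{equation}

Put $L=\ell\cdot z$, $L'=\ell^*\cdot z$ and $g=(1-sY\cdot z)^{-1}$. By \eqref{eq:adm}, the $\mathcal E$-norms of $L$ and $L'$ are at most $r/\theta$, and that of $Y\cdot z$ is at most $\theta$. Since $\|Y_i\ell_j\|\le\delta$, both $(Y\cdot z)L$ and $L'(Y\cdot z)$ have norm at most $n^2\delta$. Hence, for small $\delta$,
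$$\|gL\|_{\mathcal E},\ \|L'g\|_{\mathcal E}\le\frac r\theta+\frac{n^2\delta}{1-\theta}<1.$$
By \eqref{eq:fock}, $L'gL=\sum_{j,w}s^{|w|}\tau(Y_w)z_jz_wz_j$ has scalar coefficients. So the formula
$$D_s(Z)=1-Z\cdot z+L'gL,\qquad D_s(Z)^{-1}=\sum_vB_v^s(Z)z_v$$
defines polynomials with the required leading terms. We have
$$D_s(X_s)=(1-L'g)\,g^{-1}(1-gL),$$
so $D_s(X_s)^{-1}$ is bounded in $\mathcal E$ uniformly in $s$. The map $(s,Z)\mapsto D_s(Z)\in\mathcal E$ is Lipschitz. Both estimates now follow from the Neumann series, the resolvent identity and \eqref{eq:pair}. Finally $L'g\Omega=0$, so
$$D_s(X_s)^{-1}\Omega=(1-gL)^{-1}g\Omega=(1-\omega\cdot z)^{-1}\Omega.\qedhere$$
\end{proof}

For $c\in\mathcal F$ we may now define $B^s[c](Z)=\sum_l\sum_{|v|=l}c_vB_v^s(Z)$.

\begin{lem}\label{lem:gram}
If $\delta$ is small, there are continuous maps $c^i:[0,1]\to\mathcal F$ such that $B^s[c^i(s)](X_s)=E_{W^*(X_s)}(Y_i)$.
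\end{lem}

\begin{proof}
We invert the Gram matrix of the vectors $\omega_v\Omega$. The recursion we use was suggested by Cartier--Foata inversion \cite{cf}.

For an operator $T$ on $\mathcal F$, let $1_k\otimes T$ vanish in degrees less than $k$ and send $e_{uv}$ to $e_u\otimes Te_v$ when $|u|=k$. Here $\otimes$ is concatenation. The operators with $\tn T=\sup_{k\ge0}\|1_k\otimes T\|<\infty$ form a unital Banach algebra. The map
$$\sigma(T)=1+1_1\otimes(T-1)$$
is multiplicative, fixes $1$, and does not increase distances in this algebra. Note that $\sigma^k(T)$ is the identity in degrees less than $k$.

For $a,b\ge0$ let $m_{b,a}$ vanish in degrees less than $a$, and put
$$m_{b,a}e_{vu}=\sum_{|w|=b}\tau(Y_w^*Y_v)\,e_{wu}\qquad(|v|=a).$$
Thus $m_{0,0}=1$. We claim that
\begin{equation}\label{eq:m}
\tn{m_{b,a}}\le\min\big(\theta^{a+b},(2n)^{a+b}\delta\big)\qquad(a+b\ge1).
\end{equation}
Let $c$ be homogeneous and evaluate $(1_k\otimes m_{b,a})c$ at admissible tuples. The result has the form
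$$\sum c_{u'vu}\,\tau(Y_w^*Y_v)\,x'_{u'}x''_wx'''_u,$$
where $x'_{u'}$, $x''_w$ and $x'''_u$ are the products of the entries of consecutive groups of the tuples. Since $\tau(Y_w^*Y_v)=\langle Y_v\rho_w\Omega,\Omega\rangle$, this is a compression of
$$\sum c_{u'vu}(x'_{u'}\otimes1)(1\otimes Y_v)\,\Pi\,(x_u'''\otimes1),\qquad\Pi=\sum_{|w|=b}x''_w\otimes\rho_w.$$
The operator $\Pi$ is a product of $b$ operators of norm at most $\theta$, and $Y/\theta$ is admissible. This gives the bound $\theta^{a+b}\|c\|$. For the second bound treat the $n^{a+b}$ pairs $(v,w)$ separately. Selecting the subword $v$ amounts to evaluating at coordinate tuples, which are admissible. Inserting $x_w''$ costs a factor $2^b$, and $|\tau(Y_w^*Y_v)|\le\delta$. This proves \eqref{eq:m}.

Fix $1<\lambda<1/\theta$. By \eqref{eq:m} and dominated convergence, for small $\delta$ we have
$$\sum_{a+b\ge1}(b+1)\lambda^{b+1}\tn{m_{b,a}}\le\lambda-1<1.$$
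Consequently
$$A\longmapsto1-\sum_{a+b\ge1}s^{a+b}\sigma(A)\sigma^2(A)\cdots\sigma^b(A)\,m_{b,a}A$$
is a strict contraction of the ball $\tn{A-1}\le\lambda-1$, uniformly in $s$. Its fixed point $A=A_s$ is continuous in $s$ and satisfies
\begin{equation}\label{eq:A}
\sum_{a,b\ge0}s^{a+b}\sigma(A)\cdots\sigma^b(A)\,m_{b,a}A=1.
\end{equation}

Define $\Gr:\mathcal F\to\prod_l\mathcal F_l$ by $(\Gr c)_w=\langle B^s[c](X_s)\Omega,\omega_w\Omega\rangle$. Each coordinate is continuous in $c$, and $\sigma^k(\Gr)$ is defined by the same formula as before. Expanding at the first creation operator gives
$$\omega_v\Omega=s^{|v|}Y_v\Omega+\sum_{v=v'jv''}s^{|v'|}Y_{v'}\ell_j\omega_{v''}\Omega.$$
By \eqref{eq:fock},
$$\langle\omega_v\Omega,\omega_w\Omega\rangle=s^{|v|+|w|}\tau(Y_w^*Y_v)+\sum_{\substack{v=v'jv''\\w=w'jw''}}s^{|v'|+|w'|}\tau(Y_{w'}^*Y_{v'})\langle\omega_{v''}\Omega,\omega_{w''}\Omega\rangle.$$
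In other words,
\begin{equation}\label{eq:G}
\Gr=\sum_{a,b\ge0}s^{a+b}\sigma^{b+1}(\Gr)\,m_{b,a}.
\end{equation}

We claim that $\Gr A=\sigma(\Gr)$. Let $\pi_l$ be truncation to degrees at most $l$, with $\pi_{-1}=0$, and assume inductively that $\pi_{l-1}\Gr A=\pi_{l-1}\sigma(\Gr)$. Then $\pi_l\sigma^k(\Gr)\sigma^k(A)=\pi_l\sigma^{k+1}(\Gr)$ for all $k\ge1$. Hence
$$\pi_l\sigma(\Gr)\sigma(A)\cdots\sigma^b(A)=\pi_l\sigma^{b+1}(\Gr).$$
Multiplying \eqref{eq:A} on the left by $\pi_l\sigma(\Gr)$ and using \eqref{eq:G} gives $\pi_l\Gr A=\pi_l\sigma(\Gr)$. This proves the claim. It follows that $\Gr A\sigma(A)\cdots\sigma^l(A)=\sigma^{l+1}(\Gr)$, which is the identity on $\mathcal F_l$.

Now put $f_l=s^lm_{l,1}e_i\in\mathcal F_l$ and
$$c^i(s)=\sum_{l\ge0}A\sigma(A)\cdots\sigma^l(A)f_l.$$
The $l$th term has norm at most $2(\lambda\theta)^{l+1}$, so $c^i$ is a continuous map into $\mathcal F$. We have $\Gr c^i(s)=\sum_lf_l$, that is,
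$$\langle B^s[c^i(s)](X_s)\Omega,\omega_w\Omega\rangle=s^{|w|}\tau(Y_w^*Y_i)=\langle Y_i\Omega,\omega_w\Omega\rangle$$
for all $w$. By Lemma \ref{lem:series}, the vectors $\omega_w\Omega$ span a dense subspace of $L^2(W^*(X_s))$. Since $B^s[c^i(s)](X_s)\in W^*(X_s)$, the lemma follows.
\end{proof}

\begin{thm}\label{thm:sub}
For all $n$ and $r<1$ there is $\delta>0$ such that, whenever $\|Y\|_{\row}\le r$ and $\|Y\|_2\le\delta$, there is a trace preserving isomorphism $C^*(1,Y+S)\cong C^*(1,S)$.
\end{thm}

\begin{proof}
We may assume $r\ge1/2$. By Lemmas \ref{lem:series} and \ref{lem:gram}, the maps $F_s=(B^s[c^i(s)])_{i=1}^n$ satisfy the hypotheses of Lemma \ref{lem:flow} on the ball of radius $\eta/2$ about $X_{s_0}$.
\end{proof}

\section{Finite Free Entropy and the Threshold}

\begin{thm}\label{thm:main}
Let $n\ge2$, and let $Y$ range over self-adjoint $n$-tuples free from a standard semicircular $n$-tuple $S$.
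\begin{enumerate}
\item For every $\delta>0$ there is $Y$ with $\|Y\|_{\row}\le1$, $\|Y\|_2\le\delta$ and $\chi(Y+S)\ge\chi(S)$ such that $W^*(Y+S)$ is a strongly solid II$_1$-factor with the Haagerup property and $\Lambda=1$ which does not embed, even non-unitally, into a free group factor.
\item For every $\delta>0$ and every tracial von Neumann algebra $N$ with separable predual there is $Y$ with $\|Y\|_{\row}\le1$ and $\|Y\|_2\le\delta$ such that $N$ embeds into $W^*(Y+S)$. If $N$ is embeddable, one can also arrange that $\chi(Y+S)\ge\chi(S)$.
\item For every $r<1$ there is $\delta>0$ such that $W^*(Y+S)\cong L(\F_n)$ whenever $\|Y\|_{\row}\le r$ and $\|Y\|_2\le\delta$.
\end{enumerate}
\end{thm}

\begin{proof}
Part (3) follows from Theorem \ref{thm:sub}. For (2), apply Theorem \ref{thm:recover} and Lemma \ref{lem:entropy} to the singularly generated factor $P=(N*L(\F_2))\bar\otimes R$, which is embeddable if $N$ is.

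For (1) we adapt the examples of \cite{hs}. Let $\mu$ be a symmetric singular probability measure on the circle whose Fourier coefficients tend to zero, for instance the Riesz product $\prod_{k\ge1}(1+k^{-1/2}\cos3^kt)$. Let $G=(\Z/2)\wr\Z$, an amenable i.c.c.\ group. The function equal to $\hat\mu$ on the acting subgroup $\Z$ and to zero elsewhere is real, positive definite and in $c_0(G)$. Let $(H,\xi)$ be its cyclic orthogonal representation. It is mixing. Its kernel is therefore a finite normal subgroup, hence trivial. Put
$$P=\Gamma(H)''\rtimes G,\qquad R=L(G).$$
Then $P$ is embeddable and non-amenable. Since $G$ is i.c.c.\ and the action is mixing, $R'\cap P=\mathbb C$.

The factor $P$ is generated by $R$ and $s(\xi)$. If $t$ is the unitary generating $L(\Z)$, then $\tau(t^js(\xi)t^ks(\xi))=\delta_{j,-k}\hat\mu(j)$. So the spectral measure of $s(\xi)$ over $L(\Z)$ is the law of $(xy,y)$, where $x$ has law $\mu$ and $y$ is independent and uniform on the circle. This measure is singular. Hence $s(\xi)$ is singular over $R$, and $P$ is singularly generated.

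Every corner of a free group factor embeds unitally into some $L(\F_{t'})$ with $1<t'<\infty$. Since $P$ is non-amenable and generated by $R$ and an element singular over $R$, Theorem \ref{thm:pt} shows that $P$ embeds into no such corner.

Take $Y$ from Theorem \ref{thm:recover}. Then $\chi(Y+S)\ge\chi(S)$ by Lemma \ref{lem:entropy}. The factor $W^*(Y+S)$ contains a copy of $P$, so it embeds into no corner of a free group factor. It is contained in $P*L(\F_n)$, which by \eqref{eq:bog} and Theorem \ref{thm:hs} is strongly solid and has the Haagerup property and $\Lambda=1$.
\end{proof}

\begin{rem}
The tuples in (1) have free entropy dimension $n$, so they also settle the version of Brown's question for free entropy dimension. They satisfy $\Phi^*(Y+S)\le n$, and their entropy is within $\delta^2/2$ of the maximum for their $2$-norm. The bound $n\ge2$ is needed because one variable generates an abelian algebra.
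\end{rem}

\begin{cor}
Fix $n\ge2$. The subalgebras of factors $W^*(Y+S)$ with $\chi(Y+S)>-\infty$ are exactly the embeddable algebras. No II$_1$-factor with separable predual contains copies of all these factors.
\end{cor}

\begin{proof}
Finite free entropy implies embeddability, so the first assertion follows from Theorem \ref{thm:main}(2). By \cite{nps}, no separable II$_1$-factor contains all the twisted group algebras $L_\alpha(\Z^2)\rtimes SL_2(\Z)$. As $SL_2(\Z)=\Z/4*_{\Z/2}\Z/6$, these are free products of hyperfinite algebras amalgamated over a hyperfinite algebra. They are therefore embeddable \cite{bdj}.
\end{proof}

The last section of \cite{brown} raises the possibility that finite free entropy implies no approximation property beyond the existence of microstates. For weak exactness, this follows from the argument given there and Osajda's residually finite non-exact groups \cite{osajda}. The corollary proves it for every property that passes to subalgebras.

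\section{Which Free Products Have Generators of Finite Free Entropy?}

Theorem \ref{thm:recover} places $W^*(Y+S)$ between two known algebras without identifying it. One may ask for more.

\begin{center}
{\em If $P$ is a finitely generated embeddable II$_1$-factor, does some $P*L(\F_m)$ have generators of finite free entropy?}
\end{center}

We have not been able to decide this in general. The answer is positive for singularly generated factors and for factors with property T. In both cases we leave one variable unperturbed.

\begin{prop}
Let $P$ be singularly generated and $m\ge1$. There are a standard semicircular $a\in P$ and a self-adjoint $y\in P$ such that, for every $\epsilon>0$,
$$W^*(a,S_1+\epsilon y,S_2,\dots,S_m)=P*L(\F_m).$$
If $P$ is embeddable, this tuple has free entropy at least $\chi_{m+1}$.
\end{prop}

\begin{proof}
Write $R=\bar\bigotimes M_2$ and let $a$ be a standard semicircular generator of its diagonal $D$. Put $f_k=e_{00}^{\otimes k}$ and $u_k=e_{00}^{\otimes(k-1)}\otimes e_{10}$. The $u_k$ normalize $D$ and together with $D$ they generate $R$. Take $y_*$ from Lemma \ref{lem:force} for $p=1-f_1$, and set
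$$y=y_*+\sum_{k\ge1}2^{-k}(u_k+u_k^*).$$
Let $Q$ be the algebra generated by the tuple and let $x=S_1+\epsilon y$. Since $E_P((f_{k-1}-f_k)xf_k)=\epsilon2^{-k}u_k$ is singular over $D$, \eqref{eq:filter} gives $R\subset Q$. Since $E_P(pxp)=\epsilon y_*$, \eqref{eq:filter} and Lemma \ref{lem:force} give $P\cap Q=P$. Hence $S_1\in Q$ as well. The entropy bound is Lemma \ref{lem:entropy}.
\end{proof}

\begin{prop}
Let $P$ be a II$_1$-factor with property T and let $a\in P$ be a standard semicircular element. There is a self-adjoint tuple $Y=(Y_1,\dots,Y_m)$ in $P$ such that
$$W^*(a,Y+\epsilon S)=P*L(\F_m)$$
for all small $\epsilon>0$. If $P$ is embeddable, this tuple has finite free entropy.
\end{prop}

\begin{proof}
By \cite[Proposition 1]{cj} there are $Y$ and $K$ such that any vector $\xi$ in any $P$-$P$ bimodule lies within $K\max_i\|Y_i\xi-\xi Y_i\|$ of a central vector. Let $\epsilon<1/(4K)$, $M=P*L(\F_m)$ and $Q=W^*(a,Y+\epsilon S)$. Identify $M$ with its first copy in $M*_QM$, and write $x'$ for the image of $x\in M$ in the second copy. Put
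$$D_i=Y_i'-Y_i=\epsilon(S_i-S_i').$$
There is $\zeta\in L^2(M*_QM)$ with $\|\zeta\|_2\le K\max_i\|D_i\|_2$ and $x'(1+\zeta)=(1+\zeta)x$ for all $x\in P$. In particular $D_i=[\zeta,Y_i]-D_i\zeta$.

Since $a'=a$, the vector $\zeta$ commutes with $a$, and so does its projection onto $L^2(M)$. That projection is singular over $W^*(a)$, so it lies in $L^2(P)$. Hence $\tau(S_i[\zeta,Y_i])=\tau([Y_i,S_i]\zeta)=0$. Using the symmetry which exchanges the two copies of $M$, we find
$$\|D_i\|_2^2=2\epsilon\,\tau(S_iD_i)=-2\epsilon\,\tau(S_iD_i\zeta)\le4\epsilon\|D_i\|_2\|\zeta\|_2.$$
Thus $\|\zeta\|_2\le4\epsilon K\|\zeta\|_2$, and $\zeta=0$. So $x'=x$ for all $x\in P$, which means that $P\subset Q$. Then $Q=M$. Finiteness of the entropy follows from Lemma \ref{lem:entropy} by scaling.
\end{proof}

\end{document}
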